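\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\newtheorem{iconj}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\T{\mathbf{T}}
\def\Fb{\overline{\mathbf{F}}_p}
\def\N{\mathrm{N}}
\def\GL{\mathbf{GL}}
\def\SL{\mathbf{SL}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
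\def\cM{\mathcal{M}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fd{\mathfrak{d}}
\def\fg{\mathfrak{g}}
\def\fj{\mathfrak{j}}
\def\fl{\mathfrak{l}}
\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\fr{\mathfrak{r}}
\def\fs{\mathfrak{s}}
\def\fN{\mathfrak{N}}
\def\fP{\mathfrak{P}}
\def\Lalg{L^{\mathrm{alg}}}

\begin{document}

\title{CM points modulo $p$ and horizontal \\ non-vanishing of Hecke $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study class group orbits of ordinary CM points on powers of a Hilbert modular variety in characteristic $p$. We prove that these orbits equidistribute for the Zariski topology as the discriminant grows, provided that no proper subfield of the totally real field has as many primes above $p$ as the field itself. For the remaining odd unramified $p$ we obtain the same conclusion in the presence of an auxiliary split prime, which is always available when the CM field is fixed. As an application we prove horizontal analogues of Hida's theorem on the non-vanishing modulo $p$ of Hecke $L$-values, in which either a prime conductor or the CM field varies.
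\end{abstract}

\tableofcontents

\section*{Introduction}

Fix a totally real field $F$ of degree $n\ge 2$, an odd prime $p$ unramified in $F$, and embeddings of $\overline{\Q}$ into $\C$ and $\C_p$. Let $K$ be a CM quadratic extension of $F$, and let $\Sigma$ be a $p$-ordinary CM type, so that no $p$-adic place of $K$ is induced by both $\Sigma$ and $\overline{\Sigma}$. We identify $\Sigma$ with the set of real embeddings of $F$.

Let $k\ge 1$, let $\kappa=(\kappa_\sigma)_{\sigma\in\Sigma}$ be a tuple of nonnegative integers, and let $\varphi$ be a character of $(\cO_F/\fn)^\times$, with $\fn$ prime to $p$. We say that a Hecke character $\lambda$ of $K$ has \emph{type} $(k,\kappa,\varphi)$ if it is defined modulo an ideal $\fN$ with $\cO_K/\fN=\cO_F/\fn$, and takes the value
\begin{equation}\label{e:type}
\varphi(\alpha)\prod_{\sigma\in\Sigma}\frac{\sigma(\overline\alpha)^{\kappa_\sigma}}{\sigma(\alpha)^{k+\kappa_\sigma}}
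\end{equation}
on the principal ideal generated by an element $\alpha$ prime to $\fN$. By theorems of Damerell, Shimura and Katz, for each finite order character $\chi$ the number
\begin{equation}\label{e:lalg}
\Lalg(\lambda\chi)=\prod_{\sigma\in\Sigma}\frac{\Gamma(k+\kappa_\sigma)\,\pi^{\kappa_\sigma}}{\Omega_\sigma^{\,k+2\kappa_\sigma}}\cdot L(0,\lambda\chi)
\end{equation}
is algebraic. Here the Euler factors at $\fN$ are omitted, and $(\Omega_\sigma)$ is the period vector of a $p$-integral basis of the invariant differentials on a model of $\C^\Sigma/\cO_K$ with good reduction. It is well defined up to $p$-adic units, so one may ask how often (\ref{e:lalg}) is a $p$-adic unit.

The known answers mostly concern \emph{vertical} families, in which the conductor of $\chi$ is a power of one fixed prime. The model is Washington's theorem \cite{Wa} on Dirichlet $L$-values. Hida \cite{Hi1} proved an analogue for CM fields, and Hsieh \cite{Hs} extended it. They write (\ref{e:lalg}) as a sum of values of an Eisenstein series at CM points, and use the Zariski density of these points in powers of the Hilbert modular variety modulo $p$. The density comes from the work of Chai on Hecke orbits \cite{Ch1,Ch2}.

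Less is known about \emph{horizontal} families, in which the conductor runs through the primes or the field $K$ itself varies. Burungale and Sun \cite{BS} treated Dirichlet $L$-values modulo $p$. In characteristic zero, Burungale and Hida \cite{BH} showed that the number of non-vanishing class group twists of a Rankin--Selberg $L$-value grows with the discriminant of $K$, taking the necessary density from the Andr\'e--Oort conjecture. A version modulo $p$ over $\Q$ was studied by Burungale, Hida and Tian \cite{BHT}. We know of no horizontal result modulo $p$ when $n\ge2$.

\bigskip

Our first aim is to prove two such results. Let $h_F$ denote the class number of $F$. By a ring class character of conductor $\fq$ we mean a character of $\Pic(\cO_F+\fq\cO_K)$ that does not factor through $\Pic(\cO_K)$.

\begin{ithm}\label{t:conductor}
Suppose that $p\nmid h_F$ and that $K/F$ is ramified at some finite prime. Let $\lambda$ have type $(k,\kappa,\varphi)$. For a prime $\fq$ of $F$, let $U(\fq)$ be the number of ring class characters $\chi$ of conductor $\fq$ such that $\Lalg(\lambda\chi)$ is a $p$-adic unit. Then for every $B$,
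\[ U(\fq)\longrightarrow\infty\qquad\text{as }\ \N\fq\to\infty\ \text{ with }\ \ord_p(\N\fq^2-1)\le B. \]
In particular, for every $R$ the primes $\fq$ with $U(\fq)\ge R$ have density one.
\end{ithm}

We call $p$ \emph{well split} in $F$ if every proper subfield of $F$ has fewer primes above $p$ than $F$ has. This holds if $p$ splits completely in $F$, or more generally if $F$ has a prime of degree one above $p$. When $\Q$ is the only proper subfield of $F$, it just says that $p$ is not inert.

\begin{ithm}\label{t:field}
Suppose that $p\nmid h_F$. Let $K_1,K_2,\dotsc$ be distinct CM quadratic extensions of $F$, equipped with $p$-ordinary CM types and with Hecke characters $\lambda_i$ of one fixed type. Assume that the $p$-parts of their class numbers are bounded, and that either
\begin{enumerate}
\item[\rm(a)] $p$ is well split in $F$, or
\item[\rm(b)] some prime $\ell\ne p$ splits completely in every $K_i$.
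\end{enumerate}
Then the number of class group characters $\chi$ of $K_i$ such that $\Lalg(\lambda_i\chi)$ is a $p$-adic unit tends to infinity with $i$.
\end{ithm}

\bigskip

Both theorems rest on a statement about CM points, whose proof occupies most of the paper. Let $X$ be the ordinary locus of the Hilbert modular variety of $F$ over $\Fb$. Every closed point of $X$ is a CM point, so the Andr\'e--Oort conjecture has no literal analogue. The question must instead be asked about whole class group orbits.

If $A$ is an ordinary abelian variety of dimension $n$ over $\Fb$ with an action of $\cO_F$, then its ring of $\cO_F$-linear endomorphisms is an order $\cO$ in a CM extension of $F$. A class $c=[\fa]\in\Pic(\cO)$ acts by $c\cdot A=\fa\otimes_\cO A$. Let $\|c\|$ denote the least index in $\cO$ of an integral ideal in the class $c$.

Fix $r\ge1$. Consider a sequence of such varieties $A_i$, with orders $\cO_i\subset K_i$, and classes $c_{i,1},\dotsc,c_{i,r}\in\Pic(\cO_i)$ such that
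\begin{equation}\label{e:far}
\disc(\cO_i)\longrightarrow\infty,\qquad \|c_{i,j}\,c_{i,j'}^{-1}\|\longrightarrow\infty\quad(j\ne j').
\end{equation}
For a closed subset $Z\subset X^r$, put
\[
\delta_i(Z)=\frac{\#\{c\in\Pic(\cO_i):\ (cc_{i,1}\cdot A_i,\dotsc,cc_{i,r}\cdot A_i)\text{ underlies a point of }Z\}}{\#\Pic(\cO_i)}.
\]
The second condition in (\ref{e:far}) keeps the orbits away from any fixed Hecke or Frobenius correspondence. The following is the natural counterpart in characteristic $p$ of the density used in \cite{BH}, and of the mixing conjecture of Michel and Venkatesh \cite{MV}.

\begin{iconj}\label{c:main}
If $Z\subset X^r$ is closed and nowhere dense, then $\delta_i(Z)\to0$.
\end{iconj}

For the modular curve the case $r=1$ is immediate, because a proper closed subset is finite. For a product of two modular curves, Edixhoven and Richard \cite{ER} proved a closely related result under the generalized Riemann hypothesis. For $n\ge 2$ there is already something to prove when $r=1$, since a hypersurface contains infinitely many CM points.

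\begin{ithm}\label{t:main}
Conjecture~$\ref{c:main}$ holds if
\begin{enumerate}
\item[\rm(a)] $p$ is well split in $F$, or
\item[\rm(b)] some prime $\ell\ne p$ splits completely in every $K_i$.
\end{enumerate}
\end{ithm}

Part (a) settles the conjecture for well split $p$, with no condition on the CM fields. Part (b) settles it for every $p$ when the CM field is fixed and the conductor varies, and it also covers almost all CM fields (Corollary~\ref{c:almostall}). We do not treat sequences that satisfy neither (a) nor (b), and our method gives no rate of convergence or of growth.

\bigskip

Let us describe the proof. If the conjecture fails, there is a minimal closed set $Y\subset Z$ that carries a positive proportion of the orbits. A recurrence argument in the class group shows that $Y$ inherits a symmetry from every prime of $F$ that splits in all the $K_i$. Because the points are ordinary, the primes above $p$ always split, and so $Y$ is periodic under each partial Frobenius map.

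The total Frobenius imposes no condition on $Y$, but the partial ones do. At a periodic point, the partial Frobenius at $\fp$ contracts the Serre--Tate coordinates at $\fp$ and acts on the other coordinates through units of infinite order. We combine this with the local stabilizer principle and the rigidity argument of Chai \cite{Ch1,Ch2}. The passage from local to global information follows the pattern of Chai's work and of Hida's \cite{Hi2}, and uses the isogeny theorems of Zarhin and de Jong. In case (b) we use $\ell$-adic monodromy instead, as Edixhoven and Yafaev \cite{EY} do in characteristic zero, and conclude with Chai's theorem on ordinary Hecke orbits.

To reach the $L$-values, we smooth the partial zeta values at an auxiliary ideal so that they become $p$-integral. If few $L$-values were units, a determinant of bounded size in the smoothed values would vanish modulo $p$ along the whole orbit, and Theorem~\ref{t:main} forbids this.

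Section~\ref{s:ordinary} collects the facts we need about the ordinary locus. In Section~\ref{s:monodromy} we prove two independence statements for subvarieties of $X^r$, one $\ell$-adic and one $p$-adic. We apply them to invariant subvarieties in Section~\ref{s:invariant}, and deduce Theorem~\ref{t:main} in Section~\ref{s:equi}. Theorems~\ref{t:conductor} and~\ref{t:field} are proved in Section~\ref{s:L}.

\section{The ordinary locus}\label{s:ordinary}

An \emph{RM variety} is an abelian variety of dimension $n$ with an action of $\cO_F$. Unless we say otherwise, homomorphisms of RM varieties are $\cO_F$-linear, and they need not respect polarizations.

Let $h$ be the narrow class number of $F$. Choose representatives $\fj_1=\cO_F,\fj_2,\dotsc,\fj_h$ of the narrow ideal classes and an integer $N_0\ge4$, all prime to $p$. Let $X_\nu$ be the ordinary locus in the moduli scheme of RM varieties with a $\fj_\nu$-polarization and a $\mu_{N_0}$-level structure. It is a smooth, geometrically irreducible variety of dimension $n$ over $\F_p$ (see \cite{Ra}, \cite{DR}). We write $X$ for the disjoint union of the $X_\nu$ over $\Fb$, and $A_x$ for the RM variety underlying a geometric point $x$. Changing $N_0$ replaces $X$ by a variety with a common finite cover, so Conjecture~\ref{c:main} does not depend on $N_0$. Whenever a prime $\ell$ is given, we take $N_0$ prime to $\ell$.

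\subsection{CM orbits}

Let $A$ be an ordinary RM variety over $\Fb$. A Frobenius endomorphism of $A$ generates a CM quadratic extension $K$ of $F$, which is its own centralizer because it has degree $2n$. Thus $\cO=\End(A)$ is an order in $K$ containing $\cO_F$.

The group $A[p^\infty]$ is the product of its connected and \'etale parts, and $\cO\otimes\Z_p$ is saturated in $\End(A[p^\infty])=(\cO_F\otimes\Z_p)^2$. The two rings have the same rank, so they are equal. Hence $\cO$ is maximal at $p$ and each $\fp\mid p$ splits as $\fP\overline\fP$. We label these primes so that $A[\fP^\infty]$ is connected.

For invertible $\cO$-ideals $\fa,\fb$, the tensor construction gives
\begin{equation}\label{e:hom}
\Hom(\fa\otimes A,\ \fb\otimes A)=\fb\fa^{-1}.
\end{equation}
In particular, every variety in the orbit of $A$ has endomorphism ring $\cO$.

\begin{lemma}\label{l:disc}
If $\alpha\in\cO$ does not lie in $F$, then $\disc(\cO)\le 4^n d_F^2\,\N_{K/\Q}(\alpha)$. Consequently $\cO^\times=\cO_F^\times$ when $\disc(\cO)$ is large, and $\#\Pic(\cO)\to\infty$ as $\disc(\cO)\to\infty$.
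\end{lemma}

Here $\disc(\cO)$ and $d_F$ are the absolute values of the discriminants of $\cO$ and $F$.

\begin{proof}
The suborder $\cO_F[\alpha]$ has discriminant $d_F^2\,|\N_{F/\Q}((\alpha-\overline\alpha)^2)|$, and $|\alpha-\overline\alpha|\le2|\alpha|$ in every complex embedding. This proves the inequality and the statement on units. A generator of a principal power of $\fP$ does not lie in $F$, so the order of $\fP$ in $\Pic(\cO)$ tends to infinity.
\end{proof}

\subsection{Correspondences}

Let $\fl\nmid pN_0$ be a prime of $F$, and let $A$ be an RM variety over an algebraically closed field. Every lattice in the two-dimensional $F_\fl$-space $V_\fl A$ determines an RM variety $A'$, with a quasi-isogeny $A'\to A$ that is an isomorphism away from $\fl$. If the lattice is at distance $m$ from $T_\fl A$ in the Bruhat--Tits tree, we call any variety isomorphic to $A'$ an \emph{$\fl^m$-neighbor} of $A$.

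\begin{lemma}\label{l:corr}
Each of the relations ``$A_{x'}$ is isomorphic to $A_x$'' and ``$A_{x'}$ is an $\fl^m$-neighbor of $A_x$'' defines a closed subset of $X\times X$ that is finite over both factors.
\end{lemma}

\begin{proof}
The $\fl^m$-neighbors of $A$ are the varieties $\fl^e\otimes(A/C)$, where $C\cong\cO_F/\fl^m$ and $0\le e<h_F$. The choices of $C$ and of a level structure are parametrized by a finite \'etale cover of $X$. The polarizations of the required kind form a torsor under the totally positive units. Two polarizations give the same point of $X$ if they differ by the square of a unit congruent to $1$ modulo $N_0$, so finitely many of them suffice. Each relation is therefore the image in $X\times X$ of a finite cover of the first factor. Both relations are symmetric, and the lemma follows.
\end{proof}

Let $\cR(\fl^m)\subset X^r\times X^r$ be the relation of being $\fl^m$-neighbors in every coordinate. For a closed subset $Y\subset X^r$, let $\widetilde Y$ be the set of points having the same underlying tuple of RM varieties as some point of $Y$. By Lemma~\ref{l:corr}, the set $\widetilde Y$ is closed and has the same dimension as $Y$.

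\subsection{Partial Frobenius maps}

For $\fp\mid p$, choose a totally positive generator $\varpi_\fp$ of $\fp^h$. Define $\Phi_\fp\colon X\to X$ by dividing $A$ by the connected part of $A[\varpi_\fp]$. The quotient carries the image of the level structure, and the polarization whose pullback is $\varpi_\fp$ times the given one.

The maps $\Phi_\fp$ commute and are defined over $\F_p$. Their product is the $p^h$-power Frobenius, up to an automorphism of $X$. Each $\Phi_\fp$ is therefore a finite homeomorphism under which every closed point is periodic. On RM varieties over $\Fb$ it is given by $A\mapsto\fP^{-h}\otimes A$. We let $\Phi_\fp$ act diagonally on $X^r$.

Let $x\in X(\Fb)$, and let $T_x$ be the \'etale $p$-adic Tate module of $A_x$. It is free of rank one over $\cO_F\otimes\Z_p$, and we choose a generator $e_x$. The polarization identifies $T_x$ with the corresponding module for the dual variety. By Serre--Tate theory \cite[Theorem 2.1]{Ka2}, the formal completion of $X$ at $x$ is a formal torus with character group $\cO_F\otimes\Z_p$. The character indexed by $a$ is the function
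\[ q_x(a)=q(ae_x,e_x), \]
where $q(\cdot,\cdot)$ is the Serre--Tate pairing of the universal deformation. The CM field $K$ of $x$ acts on $T_x\otimes\Q$ through the map
\begin{equation}\label{e:etale}
K\longrightarrow\prod_{\fp\mid p}K_{\overline\fP}=\prod_{\fp\mid p}F_\fp .
\end{equation}

\begin{lemma}\label{l:local}
Suppose that $\Phi_\fp^m(x)=x$ with $m\ge1$. Let $\beta\in\cO$ be the resulting endomorphism of $A_x$, so that $\beta\cO=\fP^{mh}$ and $\beta\overline\beta=\varpi_\fp^m$. Then $\Phi_\fp^m$ pulls $q_x(a)$ back to $q_x(ua)$, where $u=\overline\beta/\beta$ acts through $(\ref{e:etale})$. The component of $u$ at $\fp$ is divisible by $p$, and its other components are units.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be a deformation of $x$ and $\mathcal A'$ its image under $\Phi_\fp^m$. The quotient map $\mathcal A\to\mathcal A'$ lifts $\beta$, and the dual of $\beta$ corresponds to $\overline\beta$. The lifting criterion of \cite[Theorem 2.1]{Ka2} gives $q_{\mathcal A'}(\beta v,v')=q_{\mathcal A}(v,\overline\beta v')$ for $v,v'\in T_x$. Since $\beta$ has connected kernel, it acts invertibly on $T_x$, and the formula follows. The last assertion holds because $u$ generates $(\overline\fP/\fP)^{mh}$.
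\end{proof}

\section{Monodromy of free subvarieties}\label{s:monodromy}

Let $Y\subset X^r$ be closed and irreducible. Let $\mathbf{K}$ be an algebraic closure of $\Fb(Y)$, let $\eta\in Y(\mathbf{K})$ be the tautological point, and let $B_1,\dotsc,B_r$ be the RM varieties underlying $\eta$. They are defined over the function field $L$ of a model of $Y$ over a finite field. We write $L^s\subset\mathbf{K}$ for the separable closure of $L$.

\begin{definition}
The subvariety $Y$ is \emph{free} if none of the $r$ projections $Y\to X$ is constant and no two of the RM varieties $B_j$ are isogenous over $\mathbf{K}$.
\end{definition}

We assume throughout this section that $Y$ is free.

\subsection{Endomorphisms}

We rely on the following results. In their statement, homomorphisms are arbitrary homomorphisms of abelian varieties.

\begin{theorem}\label{t:tate}
Let $B$ and $B'$ be abelian varieties over a finitely generated field $L$ of odd characteristic $p$, and let $\ell\ne p$ be a prime.
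\begin{enumerate}
\item[\rm(i)] {\rm(Zarhin \cite{Za1,Za2})} The Galois module $V_\ell B$ is semisimple, and
\[ \Hom_L(B,B')\otimes\Q_\ell=\Hom_{\Gal(L^s/L)}(V_\ell B,V_\ell B'). \]
\item[\rm(ii)] {\rm(de Jong \cite[Theorem 2.6]{dJ})} We have
\[ \Hom_L(B,B')\otimes\Z_p=\Hom_L(B[p^\infty],B'[p^\infty]). \]
\item[\rm(iii)] {\rm(Grothendieck, see \cite{Oo})} If the geometric endomorphism algebra of $B$ contains a commutative semisimple subalgebra of dimension $2\dim B$, then $B$ is geometrically isogenous to an abelian variety defined over $\Fb$.
\end{enumerate}
\end{theorem}

Taking commutants of $\cO_F$ gives the $\cO_F$-linear versions of (i) and (ii).

\begin{lemma}\label{l:end}
Over $\mathbf{K}$ we have $\End(B_j)=\cO_F$, and $\Hom(B_j,B_{j'})=0$ for $j\ne j'$.
\end{lemma}

\begin{proof}
The $F$-algebra $\End(B_j)\otimes\Q$ is semisimple. If it were larger than $F$, then Theorem~\ref{t:tate}(iii) would make $B_j$ a quotient of $B_{\mathbf{K}}$ by a finite subgroup scheme, with $B$ ordinary over $\Fb$. Such a subgroup is the product of an \'etale group and a multiplicative one, and so is defined over $\Fb$. Then $B_j$ descends to $\Fb$, together with its $\cO_F$-action, polarization and level structure. This makes the $j$th projection constant, which is excluded.

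It follows that $B_j$ has no nonzero proper $\cO_F$-stable abelian subvariety. A nonzero homomorphism $B_j\to B_{j'}$ would therefore be an isogeny.
\end{proof}

\subsection{The $\ell$-adic representation}

\begin{proposition}\label{p:ladic}
Let $\fl\nmid p$ be a prime of $F$ with $F_\fl=\Q_\ell$, and put $V_j=V_\fl B_j$. The image of $\Aut(\mathbf{K}/\Fb(Y))$ in $\prod_j\GL(V_j)$ contains an open subgroup of $\prod_j\SL(V_j)$.
\end{proposition}

\begin{proof}
Let $\fg$ be the Lie algebra of the image of $\Gal(L^s/L)$. Apply Theorem~\ref{t:tate}(i) over the finite separable extensions of $L$ and take $\fl$-components. By Lemma~\ref{l:end}, the $V_j$ are absolutely irreducible and pairwise non-isomorphic $\fg$-modules. Hence $[\fg,\fg]$ maps onto each $\mathfrak{sl}(V_j)$.

Suppose that it does not map onto $\mathfrak{sl}(V_j)\times\mathfrak{sl}(V_{j'})$ for some $j\ne j'$. By Goursat's lemma its image is the graph of an isomorphism, which is induced by a linear isomorphism $t\colon V_j\to V_{j'}$. Every $z\in\fg$ normalizes this graph, so $z_{j'}-tz_jt^{-1}$ is a scalar. Its trace is zero, because both representations have cyclotomic determinant. Thus $t$ is $\fg$-equivariant, which is a contradiction.

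A subalgebra of a product of simple Lie algebras that maps onto every pair of factors is the whole product (Ribet's lemma \cite{Ri}). So $[\fg,\fg]=\prod_j\mathfrak{sl}(V_j)$. The geometric Galois group is normal in $\Gal(L^s/L)$ with abelian quotient, so the Lie algebra of its image contains $[\fg,\fg]$.
\end{proof}

\subsection{Independence of the Serre--Tate coordinates}

Let $y=(y_1,\dotsc,y_r)$ be a smooth closed point of $Y$, and let $\widehat{\cO}_y$ be the completed local ring of $Y$ at $y$. For $\fp\mid p$, write $\cO_\fp$ for the ring of integers of $F_\fp$, and put
\[
\cK_\fp=\Big\{(a_1,\dotsc,a_r)\in\cO_\fp^{\,r}:\ \prod_j q_{y_j}(a_j)=1\text{ in }\widehat{\cO}_y\Big\}.
\]
This is a $\Z_p$-submodule of $\cO_\fp^{\,r}$. It is saturated because $\widehat{\cO}_y$ is reduced.

\begin{proposition}\label{p:padic}
If $\cK_\fp$ is an $\cO_\fp$-submodule, then $\cK_\fp=0$.
\end{proposition}

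\begin{proof}
We first globalize the coordinates. Let $\cO_y^{\mathrm h}$ be the henselization of the local ring of $Y$ at $y$, embedded in $L^s$. Over $\cO_y^{\mathrm h}$, the \'etale quotient of $G_j=B_j[\fp^\infty]$ is constant. Its Tate module $T_j$ is the $\fp$-part of $T_{y_j}$, with generator $e_j$, and the connected part of $G_j$ is $\Hom_{\Z_p}(T_j,\mu_{p^\infty})$.

For $v,v'\in T_j$, the fiber of $G_j[p^m]$ over $v\bmod p^m$ is a torsor under the connected part. Pushing it out along $v'$ gives a $\mu_{p^m}$-torsor, that is, a unit of $\cO_y^{\mathrm h}$ modulo $p^m$th powers. Over $\widehat\cO_y$ this class is the Serre--Tate pairing of $v$ and $v'$, up to a universal sign in the exponent. Taking $(v,v')=(ae_j,e_j)$ and passing to $L^s$, we get $\Z_p$-linear maps
\[ Q_j\colon\cO_\fp\longrightarrow\cM:=\varprojlim_m\ L^{s\times}/(L^{s\times})^{p^m}. \]
The module $\cM$ is torsion-free, since $L^s$ has no nontrivial $p$th root of unity. Let $\xi_j\colon\Gal(L^s/L)\to\cO_\fp^\times$ give the action on $T_j$. As $B_j$ and its polarization are defined over $L$, we have
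\begin{equation}\label{e:eigen}
\tau\,Q_j(a)=Q_j(\xi_j(\tau)^2a),\qquad\tau\in\Gal(L^s/L).
\end{equation}
By Artin approximation, a unit of $\cO_y^{\mathrm h}$ that is a $p^m$th power in $\widehat\cO_y$ is already one in $\cO_y^{\mathrm h}$. Therefore $\cK_\fp$ lies in the kernel of the map $Q\colon(a_j)\mapsto\prod_jQ_j(a_j)$.

Next, the characters $\xi_j^2$ are distinct. Otherwise $\xi_j=\xi_{j'}$ for some $j\ne j'$, after an extension of $L$ of degree at most two. Consider a closed point of a smooth model of this extension, with residue field of size $p^f$. The Frobenius of the fiber of $B_j$ has characteristic polynomial $T^2-t_jT+p^f$ over $F$, and the value of $\xi_j$ at Frobenius is a root of this polynomial in $F_\fp$. As $F$ embeds in $F_\fp$, we get $t_j=t_{j'}$. By Chebotarev's theorem and semisimplicity, $V_\ell B_j$ and $V_\ell B_{j'}$ are isomorphic as Galois modules over $F\otimes\Q_\ell$. This contradicts Theorem~\ref{t:tate}(i) and Lemma~\ref{l:end}.

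Now let $\cK'$ be the largest $\cO_\fp$-submodule of $\ker Q$. It contains $\cK_\fp$. By (\ref{e:eigen}) it is stable under the diagonal matrices $(\xi_j(\tau)^2)_j$, so $\cK'\otimes\Q$ is a sum of coordinate axes of $F_\fp^{\,r}$. If $\cK_\fp\ne0$, then some $Q_j$ is therefore trivial.

In that case every fiber of $G_j[p^m]\to T_j/p^mT_j$ has an $L^s$-point, which is unique. These points split the connected-\'etale sequence of $G_j$ over $L^s$, and by uniqueness the splitting descends to $L$. The projector onto the connected part of $G_j$ is then an $\cO_F$-linear endomorphism of $B_j[p^\infty]$ that does not lie in $\cO_F\otimes\Z_p$. This contradicts Theorem~\ref{t:tate}(ii) and Lemma~\ref{l:end}.
\end{proof}

\section{Invariant subvarieties}\label{s:invariant}

We now give two criteria for a free subvariety to be a component of $X^r$.

\subsection{A rigidity lemma}

The next lemma is a case of Chai's rigidity theorem \cite{Ch2}. We need it for a single automorphism, and we include his argument, which is short in the smooth case.

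\begin{lemma}\label{l:rigid}
Let $\T$ be a formal torus over $\Fb$, and let $w$ be an automorphism of $\T$ having no root of unity among its eigenvalues on the character group. Let $W\subset\T$ be a nonempty formally smooth closed formal subscheme with $w(W)\subset W$. If no nontrivial character of $\T$ is trivial on $W$, then $W=\T$.
\end{lemma}

\begin{proof}
Replace $w$ by a power, so that $w\equiv1\pmod{p^2}$. Then $b=\log w$ is injective on characters, and $w^{p^m}=1+p^mb_m$ with $b_m\to b$. Choose coordinates $t=(t_1,\dotsc,t_e)$ on $W$, and let $x(t)$ be its universal point. We claim that for every $f$ in the ideal of $W$, the power series
\[ G(s,t)=f\big(x(s)\cdot b(x(t))\big)=\sum_\mu G_\mu(s)\,t^\mu \]
is zero.

Suppose not, and let $d$ be the least degree $|\mu|$ for which $G_\mu\ne0$. We have $b_m(x(t))^{p^m}=g_m(t^{p^m})$, where $g_m(t)$ is obtained from $b_m(x(t))$ by raising its coefficients to the power $p^m$. If $m$ is large and sufficiently divisible, then $g_m(t)$ agrees with $b(x(t))$ in all degrees up to $d$. For such $m$,
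\[ 0=f\big(w^{p^m}x(t)\big)=f\big(x(t)\cdot g_m(t^{p^m})\big)\equiv\sum_{|\mu|=d}G_\mu(t)\,t^{p^m\mu} \]
modulo terms of degree at least $(d+1)p^m$. Let $d'$ be the least order of vanishing of the $G_\mu$ with $|\mu|=d$. Once $p^m>d'$, the terms of degree $dp^m+d'$ that come from different $\mu$ involve different monomials, so they cannot cancel. This contradiction proves the claim.

The claim says that $W\cdot b(W)\subset W$. Since $W$ contains the origin, it contains the closed formal subgroup generated by $b(W)$. A proper closed formal subgroup of $\T$ is killed by a nontrivial character $a$. If our subgroup were proper, then $a\circ b$ would be a nontrivial character that is trivial on $W$. So the subgroup is $\T$.
\end{proof}

\subsection{Invariance at $p$}

\begin{proposition}\label{p:frob}
Suppose that $p$ is well split in $F$. Let $Y\subset X^r$ be free and stable under a positive power of each $\Phi_\fp$. Suppose that $Y$ has a smooth closed point $y$ whose underlying RM varieties lie in a single class group orbit. Then $\dim Y=nr$.
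\end{proposition}

\begin{proof}
Let $\cO\subset K$ be the common endomorphism ring of the $A_{y_j}$. Choose $m$ such that every $\Phi_\fp^m$ preserves $Y$ and fixes $y$. Lemma~\ref{l:local} attaches an element $\beta_{\fp,j}\in\cO$ to each coordinate $y_j$. For fixed $\fp$, these elements generate the same ideal and have the same norm to $F$, so they differ by roots of unity. After replacing $m$ by a multiple, they all equal one element $\beta_\fp$. Put $u_\fp=\overline\beta_\fp/\beta_\fp$.

We claim that the $u_\fp$ generate $K$ over $\Q$. Let $K'$ be the field they generate, and let $s$ be the number of primes of $F$ above $p$. The element $u_\fp$ has positive valuation only at $\overline\fP$ and negative valuation only at $\fP$. Hence the $2s$ primes of $K$ above $p$ restrict to distinct primes of $K'$. Since $\overline u_\fp=u_\fp^{-1}$, the field $K'$ is a quadratic extension of $K'\cap F$. So $K'\cap F$ has at least $s$ primes above $p$. As $p$ is well split, $K'\cap F=F$, and $K'=K$.

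The formal completion of $X^r$ at $y$ is a product $\prod_\fp\T_\fp$, where $\T_\fp$ is the formal torus with character group $\cO_\fp^{\,r}$. Let $W$ be the completion of $Y$ at $y$. By Lemma~\ref{l:local}, it is stable under all the $u_\fp$, acting through (\ref{e:etale}).

Fix $\fp$. The saturated $\Z_p$-module $\cK_\fp$ is stable under every $u_{\fp'}$, and by the claim these elements generate $F_\fp$ over $\Q_p$. So $\cK_\fp$ is an $\cO_\fp$-module, and Proposition~\ref{p:padic} gives $\cK_\fp=0$.

Comparing $F$ with its subfield $\Q$ shows that $s\ge2$. Hence
\[ w=\prod_{\fp'\ne\fp}u_{\fp'}\in K^\times \]
is not a root of unity. Its component at $\fp$ is a unit of infinite order, and its other components are divisible by $p$. As $a\to\infty$, the powers $w^{a!}$ therefore converge to the projection $\mathrm{pr}_\fp$ onto $\T_\fp$. The ideal of $W$ is closed, so $\mathrm{pr}_\fp(W)\subset W$.

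Thus $W_\fp=W\cap\T_\fp$ is a retract of $W$, and in particular is formally smooth. It is stable under $w$. A character of $\T_\fp$ that is trivial on $W_\fp$ is trivial on $W$, and so belongs to $\cK_\fp=0$. Lemma~\ref{l:rigid} now gives $W_\fp=\T_\fp$.

This holds for every $\fp$, so the tangent space of $Y$ at $y$ is the whole tangent space of $X^r$. As $y$ is a smooth point, $\dim Y=nr$.
\end{proof}

\subsection{Invariance at an auxiliary prime}

For a prime $\ell\nmid pN_0$, the $\ell$-power Hecke orbit of $x\in X(\Fb)$ is its orbit under the finite \'etale correspondences given by $\SL_2(F\otimes\Q_\ell)$. We use the Hilbert--Blumenthal case of Chai's density theorem.

\begin{theorem}[Chai \cite{Ch1}]\label{t:chai}
The Zariski closure of the $\ell$-power Hecke orbit of any point of $X(\Fb)$ has dimension $n$.
\end{theorem}

\begin{proposition}\label{p:hecke}
Let $\ell\nmid pN_0$ split completely in $F$, and let $Y\subset X^r$ be free. Suppose that for every $\fl\mid\ell$ there are arbitrarily large $m$ such that the first projection maps $\cR(\fl^m)\cap(Y\times Y)$ onto $Y$. Then $\dim Y=nr$.
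\end{proposition}

\begin{proof}
Fix $\fl\mid\ell$ and keep the notation of Section~\ref{s:monodromy}. Consider an automorphism $\sigma\in\Aut(\mathbf{K}/\Fb)$ together with quasi-isogenies $\phi_j\colon B_j^\sigma\to B_j$ that are isomorphisms away from $\fl$. The composites
\[ V_\fl B_j\xrightarrow{\ \sigma\ }V_\fl B_j^\sigma\xrightarrow{\ \phi_j\ }V_\fl B_j \]
define an element $\gamma=(\gamma_j)$ of $\prod_j\GL(V_j)$, and the RM variety attached to the lattice $\gamma_jT_\fl B_j$ is $B_j^\sigma$. The elements $\gamma$ obtained in this way form a group $\Gamma$. By Proposition~\ref{p:ladic}, the intersection $\Gamma_j$ of $\Gamma$ with the factor $\SL(V_j)$ is open in that factor. It is normalized by $\Gamma$.

Let $m$ be as in the hypothesis. Then $\eta$ is related by $\cR(\fl^m)$ to a point $\eta'\in Y(\mathbf{K})$. By Lemma~\ref{l:corr} this point is also generic in $Y$, so $\eta'=\sigma(\eta)$ for some $\sigma\in\Aut(\mathbf{K}/\Fb)$. This yields an element of $\Gamma$ that moves the base vertex of each of the $r$ trees by the distance $m$. So $\Gamma$ has unbounded orbits in each tree.

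A compact open subgroup of $\SL_2(\Q_\ell)$ fixes a finite nonempty set of vertices, and its normalizer preserves this set. Hence $\Gamma_j$ is not compact. Every proper open subgroup of $\SL_2(\Q_\ell)$ is compact \cite{Pr}, so $\Gamma\supset\prod_j\SL(V_j)$.

In other words, if we move the lattices $T_\fl B_j$ by arbitrary elements of $\SL(V_j)$, then the resulting tuple again underlies a geometric generic point of $Y$. We may repeat the argument at that point with another prime above $\ell$. After running through all of them, we see that every translate of $\eta$ by a Hecke correspondence from $\SL_2(F\otimes\Q_\ell)^r$ lies in $\widetilde Y$.

These correspondences are finite \'etale and $\widetilde Y$ is closed, so the same holds for the translates of any closed point of $Y$. Thus $\widetilde Y$ contains a product of $r$ Hecke orbits. By Theorem~\ref{t:chai}, $\dim Y=\dim\widetilde Y=nr$.
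\end{proof}

\section{Equidistribution of CM orbits}\label{s:equi}

\subsection{Recurrence}

\begin{lemma}\label{l:recur}
Let $S$ be a subset of density at least $2/M$ in a finite abelian group $G$, and let $t_1,\dotsc,t_M\in G$. For some $a<b$, the set of $c\in S$ with $c\,t_bt_a^{-1}\in S$ has density at least $1/M^2$ in $G$.
\end{lemma}

\begin{proof}
The densities of the sets $t_a^{-1}S$ add up to at least $2$. By inclusion-exclusion, the densities of their pairwise intersections add up to at least $1$.
\end{proof}

\begin{lemma}\label{l:tree}
Let $\Q_\ell^\times\times\Q_\ell^\times$ act diagonally on $\Q_\ell^2$, let $v$ be a vertex of the tree, and let $m,M\ge1$. There are elements $t_1,\dotsc,t_M$ of this torus such that for $a<b$, the element $t_bt_a^{-1}$ moves $v$ by a distance between $m$ and $3Mm$.
\end{lemma}

\begin{proof}
Translating $v$ by the torus does not change these distances. So we may assume that $v$ is the lattice spanned by $(1,1)$ and $(\ell^d,0)$, for some $d\ge0$. In this basis, $(z,1)$ is a triangular matrix with diagonal entries $1,z$ and off-diagonal entry $(z-1)/\ell^d$. It moves $v$ by $2d+\ord_\ell z$ if $\ord_\ell z>0$, and by $2(d-\ord_\ell(z-1))$ if $1\le\ord_\ell(z-1)\le d$.

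If $d\le Mm$, take $t_a=(\ell^{am},1)$. If $d>Mm$, take $t_a=(1+\ell^{d-am},1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

Suppose that $\delta_i(Z)$ does not tend to $0$. Choose a nonprincipal ultrafilter on the indices along which $\delta_i(Z)$ has a positive limit. For closed $W\subset X^r$, let $\delta(W)$ be the limit of $\delta_i(W)$ along it. The phrase ``for most $i$'' refers to this ultrafilter.

The function $\delta$ is monotone and subadditive. Since $X^r$ is noetherian, there is a minimal closed subset $Y\subset Z$ with $\delta(Y)>0$. By subadditivity, $Y$ is irreducible, and
\begin{equation}\label{e:minimal}
\delta(W)=0\quad\text{for every proper closed subset }W\subset Y.
\end{equation}
Let $S_i\subset\Pic(\cO_i)$ be the set counted by $\delta_i(Y)$. For $c\in S_i$, choose a point $y_i(c)\in Y$ with underlying tuple $(cc_{i,j}\cdot A_i)_j$. By (\ref{e:minimal}), every dense open subset of $Y$ contains some $y_i(c)$, for most $i$. Fix $M$ such that $S_i$ has density at least $2/M$ for most $i$.

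We first check that $Y$ is free. If a projection of $Y$ were constant, then one RM variety would have endomorphism ring $\cO_i$ for infinitely many $i$, contrary to (\ref{e:far}). Suppose next that there is an isogeny $B_j\to B_{j'}$ of degree $D$, with $j\ne j'$. It specializes to an isogeny of degree $D$ at every closed point of a dense open subset of $Y$, and hence at some $y_i(c)$ for most $i$. Such an isogeny divides multiplication by $D$. By (\ref{e:hom}), the class $c_{i,j}c_{i,j'}^{-1}$ then contains an ideal between $D\cO_i$ and $\cO_i$. So $\|c_{i,j}c_{i,j'}^{-1}\|\le D^{2n}$, again contrary to (\ref{e:far}).

\medskip

\emph{Case} (a). Fix $\fp\mid p$, and apply Lemma~\ref{l:recur} to $S_i$ and the classes $t_a=[\fP^{-ah}]$. We obtain an integer $1\le m<M$ such that, for most $i$, a proportion at least $1/M^2$ of all classes $c$ lie in $S_i$ and satisfy $\Phi_\fp^m(y_i(c))\in\widetilde Y$. By (\ref{e:minimal}), the closed set $Y\cap\Phi_\fp^{-m}(\widetilde Y)$ equals $Y$.

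Hence $\Phi_\fp^m$ maps $\widetilde Y$ into itself. Being a homeomorphism of $X^r$, it permutes the finitely many irreducible components of $\widetilde Y$ of maximal dimension. One of these is $Y$, so a positive power of $\Phi_\fp$ preserves $Y$. The smooth locus of $Y$ contains some point $y_i(c)$, and Proposition~\ref{p:frob} gives $\dim Y=nr$.

\medskip

\emph{Case} (b). Fix $\fl\mid\ell$ and $m\ge1$. The group $(K_i\otimes_FF_\fl)^\times\cong\Q_\ell^\times\times\Q_\ell^\times$ acts on $V_\fl A_i$ as a split torus. An element $t$ of this group defines an invertible $\cO_i$-ideal supported at $\fl$, and tensoring with that ideal replaces $T_\fl A_i$ by $t\,T_\fl A_i$. The Tate modules of the other varieties in the orbit are translates of $T_\fl A_i$ by the same torus, so $t$ moves all of them by the same distance.

Choose $t_1,\dotsc,t_M$ by Lemma~\ref{l:tree}, and apply Lemma~\ref{l:recur} to their classes. We obtain an integer $m'$ with $m\le m'\le3Mm$ such that, for most $i$, a proportion at least $1/M^2$ of all classes $c$ lie in $S_i$ and satisfy
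\[ y_i(c)\in\mathrm{pr}_1\big(\cR(\fl^{m'})\cap(Y\times Y)\big). \]
This set is closed by Lemma~\ref{l:corr}, so it equals $Y$ by (\ref{e:minimal}). As $\fl$ and $m$ were arbitrary, Proposition~\ref{p:hecke} gives $\dim Y=nr$.

\medskip

In both cases $Y$ is a component of $X^r$. This is impossible, because $Z$ is nowhere dense. \qed

\subsection{Almost all CM fields}

For primes $p$ that are not well split, part (b) has the following consequence. Order by discriminant the CM quadratic extensions of $F$ in which all primes above $p$ split.

\begin{corollary}\label{c:almostall}
Let $Z\subset X$ be closed and nowhere dense, and let $\epsilon>0$. For all $K$ outside a set of density zero, and every ordinary RM variety $A$ over $\Fb$ with $\End(A)\otimes\Q\cong K$, at most a proportion $\epsilon$ of the class group orbit of $A$ underlies points of $Z$.
\end{corollary}

\begin{proof}
Take distinct primes $\ell_1,\dotsc,\ell_m\nmid pN_0$ that split completely in $F$. By Theorem~\ref{t:main}(b), only finitely many exceptional fields $K$ are completely split at one of them. By \cite{DW}, the splitting conditions at finitely many primes $\fl$ of $F$ are asymptotically independent, and $\fl$ splits with density $\N\fl/(2\N\fl+2)\ge1/3$. The exceptional fields therefore have upper density at most $(1-3^{-n})^m$, for every $m$.
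\end{proof}

\section{Non-vanishing of Hecke $L$-values}\label{s:L}

Fix a type $(k,\kappa,\varphi)$, and choose $N_0$ and the $\fj_\nu$ prime to $\fn$. In this section a \emph{datum} consists of:
\begin{itemize}
\item a CM quadratic extension $K/F$ ramified at some finite prime, with a $p$-ordinary CM type $\Sigma$;
\item an order $\cO=\cO_F+\fc\cO_K$, with $\fc$ prime to $p\fn$ and $\cO^\times=\cO_F^\times$;
\item an ideal $\fN\subset\cO$ with $\cO/\fN=\cO_F/\fn$;
\item a character $\psi_0$ of the group of invertible $\cO$-ideals prime to $\fN$, given on principal ideals by (\ref{e:type}).
\end{itemize}
The abelian variety $\C^\Sigma/\cO$ has a model over $\overline\Q$ with good ordinary reduction $A$. We have $\End(A)=\cO$ because $\cO$ is maximal at $p$, and $\C^\Sigma/\fa$ reduces to $\fa\otimes A$.

Put $G=\Pic(\cO)$, and let $G^0$ be the kernel of the norm map from $G$ to the narrow class group of $F$. Since $K/F$ is ramified at a finite prime, this map is surjective by class field theory. So $G^0$ has index $h$.

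\subsection{Partial zeta values}

Let $\psi=\psi_0\chi$, where $\chi$ is a character of $G$. Define $L(s,\psi)$ as the sum of $\psi(\fb)[\cO:\fb]^{-s}$ over the invertible ideals $\fb\subset\cO$ prime to $\fN$, and define $\Lalg(\psi)$ as in (\ref{e:lalg}).

For an invertible ideal $\fa$ prime to $p\fn$, regard $\varphi$ as a function on $\fa$ through $\fa/\fN\fa=\cO_F/\fn$, extended by zero. Put
\[
\zeta(\fa)=\prod_{\sigma}\frac{\Gamma(k+\kappa_\sigma)\,\pi^{\kappa_\sigma}}{\Omega_\sigma^{\,k+2\kappa_\sigma}}\cdot
\sum_{0\ne\alpha\in\fa/\cO_F^\times}\frac{\varphi(\alpha)}{\N_{K/\Q}(\alpha)^{s}}\prod_\sigma\frac{\sigma(\overline\alpha)^{\kappa_\sigma}}{\sigma(\alpha)^{k+\kappa_\sigma}}\ \Bigg|_{s=0}.
\]
The product $\psi(\fa)^{-1}\zeta(\fa)$ depends only on the class of $\fa$. Writing $\fb=\alpha\fa^{-1}$ gives
\begin{equation}\label{e:sum}
\Lalg(\psi)=\sum_{[\fa]\in G}\psi(\fa)^{-1}\zeta(\fa).
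\end{equation}

The next proposition puts the results of Katz \cite{Ka1} in the form that we need; see Hida--Tilouine \cite[\S\S1--2]{HT} for the addition of a tame level.

\begin{proposition}\label{p:katz}
There exist a finite extension $E/\Q_p$, constants $C_1,\dotsc,C_h\in E$ that vanish if $\kappa\ne0$, and $p$-adic modular functions $f_\nu$ over $\cO_E$ on the $\fj_\nu$-polarized Igusa towers of tame level $\fn N_0$, with the following properties.
\begin{enumerate}
\item[\rm(i)] The reduction of $f_1$ is not constant.
\item[\rm(ii)] For each datum there is a $p$-adic unit $u$ such that, for all invertible $\fa$ prime to $p\fn$,
\[ \zeta(\fa)=u\cdot u(\fa)\big(C_{\nu}+f_\nu(x(\fa))\big),\qquad\nu=\nu(\fa). \]
Here $\fa\mapsto\nu(\fa)$ induces a bijection $G/G^0\to\{1,\dotsc,h\}$. The integral point $x(\fa)$ of the Igusa tower reduces to a point with underlying variety $\fa\otimes A$. The factor $u(\fa)$ lies in $\cO_E^\times$, and equals $1$ if $\kappa=0$.
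\end{enumerate}
\end{proposition}

\begin{proof}
Let $\fd$ be the different of $F$. Over $\C$, a $\fj_\nu$-polarized RM variety with a basis of differentials is a lattice $\cL\subset F\otimes\C$ with a positive isomorphism $\bigwedge^2_{\cO_F}\cL\cong\fd^{-1}\fj_\nu^{-1}$. Under this pairing, a $\mu_\fn$-level structure amounts to a surjection $\cL\to\cO_F/\fn$, through which we view $\varphi$ as a function on $\cL$. The Eisenstein series
\[
\mathcal E_\nu(\cL)=\frac{(-1)^{kn}\,\Gamma(k)^n}{\sqrt{d_F}}\sum_{0\ne l\in\cL/\cO_F^\times}\frac{\varphi(l)}{\N(l)^k\,|\N(l)|^{2s}}\ \Bigg|_{s=0}
\]
is holomorphic of weight $k$, since $n\ge2$. Its $q$-expansion at $\cL=2\pi i(\fd^{-1}+\fj_\nu^{-1}z)$ is an algebraic constant plus
\beg{equation}\label{e:qexp}
\sum_{\substack{(a,b)\in(\cO_F\times\fj_\nu^{-1})/\cO_F^\times\\ ab\gg0}}\sgn(\N a)\,(\N a)^{k-1}\varphi(b)\,q^{ab},
\end{equation}
where a unit $\varepsilon$ acts by $(\varepsilon a,\varepsilon^{-1}b)$ (see \cite[\S3.2]{Ka1}).

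Katz's operator $\theta^\kappa$ multiplies $q^\xi$ by $\prod_\sigma\sigma(\xi)^{\kappa_\sigma}$. Let $C_\nu$ be the constant term of $\theta^\kappa\mathcal E_\nu$, and put $f_\nu=\theta^\kappa\mathcal E_\nu-C_\nu$. By (\ref{e:qexp}) and the $q$-expansion principle on the Igusa tower \cite[\S1.9]{Ka1}, the function $f_\nu$ is integral. The coefficient of $q^1$ in $f_1$ is $1$, which proves (i).

A totally imaginary $\delta\in K$ with $\operatorname{Im}\sigma(\delta)>0$ for all $\sigma\in\Sigma$ defines the alternating form $(\overline vv'-v\overline{v'})/2\delta$ on $K$. The image of $\bigwedge^2\fa$ under this form is $\N_{K/F}(\fa)$ times the image of $\bigwedge^2\cO$. We may therefore choose $\delta=\delta_\fa$ so that the image is $\fd^{-1}\fj_\nu^{-1}$, and $\nu=\nu(\fa)$ then corresponds bijectively to the narrow class of $\N_{K/F}(\fa)$. The element $\delta_\fa$ is a unit at $p$, because $p$ is odd and prime to $\fa$, $\fj_\nu$ and $\disc(\cO)$.

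Fix a $p$-integral basis of differentials and a trivialization of the formal group for $\C^\Sigma/\cO$. Transport both to $\C^\Sigma/\fa$ by the prime-to-$p$ quasi-isogeny induced by the identity of $\C^\Sigma$. The trivialization, the polarization $\delta_\fa$, the surjection $\fa\to\cO_F/\fn$ and any $\mu_{N_0}$-level structure together define $x(\fa)$.

Applying the Maass--Shimura operator of order $\kappa$ to $\mathcal E_\nu$ and evaluating at the lattice $\Omega\cdot\fa$ gives
\[ \pm\, d_F^{-1/2}\prod_\sigma\big(\operatorname{Im}\sigma(\delta_\fa)\big)^{-\kappa_\sigma}\cdot\zeta(\fa) \]
(see \cite[\S3.5]{Ka1}). By Katz's comparison theorem at ordinary CM points \cite[\S\S2.4 and 2.6]{Ka1}, this algebraic number equals $(\theta^\kappa\mathcal E_\nu)(x(\fa))$ times a monomial in the $p$-adic periods. That monomial is a unit, and by our choices it is independent of $\fa$. This proves (ii), with
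\[ u(\fa)=\prod_\sigma\sigma(\delta_\fa/\delta_\cO)^{\kappa_\sigma}. \]
Since $\delta_\fa/\delta_\cO\in F$, this factor lies in $\cO_E^\times$ once $E$ contains the conjugates of $F$.
\end{proof}

The reductions of the $f_\nu$ are defined at some finite level of the Igusa towers. They give a regular function $f$ on a finite \'etale cover $I=\bigsqcup_\nu I_\nu$ of $X$. Each $I_\nu$ is irreducible by \cite{DR}, and $f$ is not constant on $I_1$.

\subsection{Smoothing}

The constants $C_\nu$ need not be integral. We remove them by the smoothing that is customary for partial zeta values of totally real fields (\cite{DR}; see also \cite{CD}). Let $\fs$ be an invertible ideal prime to $p\fn$ whose class lies in $G^0$, and put
\[ \zeta_\fs(\fa)=\zeta(\fa)-\zeta(\fa\fs). \]
Since $\nu(\fa\fs)=\nu(\fa)$, Proposition~\ref{p:katz} gives
\begin{equation}\label{e:smooth}
\zeta_\fs(\fa)=u\big(u(\fa)f_\nu(x(\fa))-u(\fa\fs)f_\nu(x(\fa\fs))\big),
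\end{equation}
which is $p$-integral. From (\ref{e:sum}) we get
\begin{equation}\label{e:smoothsum}
(1-\psi(\fs))\,\Lalg(\psi)=\sum_{[\fa]\in G}\psi(\fa)^{-1}\zeta_\fs(\fa).
\end{equation}
The values of $\psi$ on ideals prime to $p$ are $p$-adic units, so (\ref{e:smoothsum}) is $p$-integral as well. Let $P$ denote the Sylow $p$-subgroup of $G$.

\begin{lemma}\label{l:integral}
The number $\Lalg(\psi_0\chi)$ is $p$-integral for all but at most $h\cdot\#P$ characters $\chi$.
\end{lemma}

\begin{proof}
If $\Lalg(\psi)$ is not integral, then by (\ref{e:smoothsum}) the value $\psi(\fs)$ reduces to $1$ for every $\fs$ as above. Two such characters $\psi$ differ by a character of $G$ whose restriction to $G^0$ has $p$-power order.
\end{proof}

\subsection{A determinant of smoothed values}

\begin{proposition}\label{p:many}
Consider a sequence of data with $\disc(\cO_i)\to\infty$ that satisfies {\rm(a)} or {\rm(b)} of Theorem~$\ref{t:main}$. Suppose that the orders $\#P_i$ are bounded, and that $\|\rho\|\to\infty$ uniformly over the nontrivial $\rho\in P_i$. Then the number of characters $\chi$ of $G_i$ such that $\Lalg(\psi_0\chi)$ is a $p$-adic unit tends to infinity.
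\end{proposition}

\begin{proof}
Suppose not. Pass to a subsequence along which this number is bounded and $\#P_i=e$ is constant. By Lemma~\ref{l:integral}, there is an integer $R$ such that, for each $i$, fewer than $R$ of the values $\Lalg(\psi_0\chi)$ have valuation $\le0$. We now drop the index $i$.

\medskip

\emph{Choice of the classes.} We choose $a_1,\dotsc,a_R,b_1,\dotsc,b_R,s\in G^0$ such that the $r=2eR^2$ classes
\begin{equation}\label{e:shifts}
a_j\,b_{j'}\,\rho\,s^\epsilon\qquad(1\le j,j'\le R,\quad\rho\in P,\quad\epsilon\in\{0,1\})
\end{equation}
satisfy (\ref{e:far}). To see that this is possible, choose them independently and uniformly at random. The quotient of two classes in (\ref{e:shifts}) with different indices is either a nontrivial element of $P$, or is uniformly distributed in a coset of $G^0$. For fixed $D$, the number of classes with $\|c\|\le D$ is at most the number of subgroups of $\Z^{2n}$ of index at most $D$. On the other hand $\#G^0\to\infty$, by Lemma~\ref{l:disc}. So for large $i$ some choice makes all the quotients satisfy $\|c\|>D$, and we let $D$ grow slowly with $i$.

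Represent the chosen classes and the elements $\rho\in P$ by ideals $\fa_j$, $\fb_{j'}$, $\fs$ and $\fr_\rho$, all prime to $p\fn$.

\medskip

\emph{Vanishing of the determinant.} Let $H\colon G/P\to\Fb$ be the reduction of the function
\[ [\fa]\longmapsto\sum_{\rho\in P}\psi_0(\fa\fr_\rho)^{-1}\zeta_\fs(\fa\fr_\rho). \]
By (\ref{e:smoothsum}), its Fourier coefficients are the reductions of the numbers $(1-\psi(\fs))\Lalg(\psi)$, for $\psi=\psi_0\chi$ with $\chi$ trivial on $P$. Fewer than $R$ of these are nonzero. Since $G/P$ has order prime to $p$, the function $H$ is a linear combination of fewer than $R$ characters. Therefore
\begin{equation}\label{e:det}
\det\big(H(c\,a_jb_{j'})\big)_{1\le j,j'\le R}=0\qquad\text{for all }c\in G.
\end{equation}

Let $c=[\fa]$, and put $x_{j,j',\rho,\epsilon}\in I(\Fb)$ for the reduction of $x(\fa\fa_j\fb_{j'}\fr_\rho\fs^\epsilon)$. Insert (\ref{e:smooth}) in (\ref{e:det}), and remove the units $u$, $\psi_0(\fa\fa_j)^{-1}$ and $\psi_0(\fb_{j'})^{-1}$ from the rows and columns. We obtain
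\begin{equation}\label{e:det2}
\det\Big(\sum_{\rho,\epsilon}t_{j,j',\rho,\epsilon}\,f(x_{j,j',\rho,\epsilon})\Big)_{1\le j,j'\le R}=0,
\end{equation}
where each coefficient $t_{j,j',\rho,\epsilon}$ is the reduction of $\psi_0(\fr_\rho)^{-1}$ times an element of $\cO_E^\times$.

These coefficients are nonzero, and they lie in a finite field $\F_0$ that does not depend on $i$ or $c$. Indeed, $\fr_\rho^e$ is principal, so $\psi_0(\fr_\rho)^e$ is given by (\ref{e:type}). Its reduction lies in a fixed finite field, because the residue fields of $K$ above $p$ are those of $F$. As $e$ is a power of $p$, the reduction of $\psi_0(\fr_\rho)$ lies in the same field.

\medskip

\emph{The contradiction.} Number the elements of $P$, with the identity first, so that the $r$ coordinates are indexed independently of $i$. Let $I'$ be the union of those components of $I^r$ on which all coordinates with $\rho=1$ and $\epsilon=0$ lie in $I_1$.

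For a fixed vector $t\in(\F_0^\times)^r$, the left side of (\ref{e:det2}) is a regular function on $I'$. On each component of $I'$, the $R^2$ entries of the matrix depend on disjoint sets of coordinates. Each entry is non-constant, because $f$ is non-constant on $I_1$. The entries are therefore algebraically independent, and the determinant does not vanish identically on the component.

Take the union of the zero loci over the finitely many $t$, and let $Z$ be its image under the finite map $I^r\to X^r$. Then $Z$ is closed, nowhere dense and independent of $i$. By (\ref{e:det2}), every class $c=[\fa]$ with $\nu(\fa)=1$ is counted by $\delta_i(Z)$, formed with the classes (\ref{e:shifts}). Hence $\delta_i(Z)\ge1/h$ for all $i$, which contradicts Theorem~\ref{t:main}.
\end{proof}

\subsection{Proofs of Theorems~\ref{t:conductor} and~\ref{t:field}}

It remains to check the hypothesis on $P$ in Proposition~\ref{p:many}.

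\begin{lemma}\label{l:sylow}
Suppose that $p\nmid h_F$, and let $\rho\in P$ satisfy $\|\rho\|\le D$. If $\fc$ has no prime factor of norm at most $D$, and $\disc(\cO)>4^nd_F^2\,D^{\#P}$, then $\rho=1$.
\end{lemma}

\begin{proof}
Let $\fb\subset\cO$ represent $\rho$ and have index at most $D$. Then $\fb$ is prime to $\fc$. Put $e=\#P$. We have $\fb^e=\alpha\cO$ with $\N_{K/\Q}(\alpha)\le D^e$, so $\alpha\in F$ by Lemma~\ref{l:disc}. Hence $\fb^e=\overline\fb^{\,e}$.

The group of ideals prime to $\fc$ is torsion-free, so $\fb=\overline\fb$. Thus $\fb^2=\fb\overline\fb$ is extended from $F$, and $\rho^{2h_F}=1$. As $\rho$ has $p$-power order, it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{t:field}$]
The discriminants of the $K_i$ tend to infinity. For large $i$, the extension $K_i/F$ is therefore ramified at a finite prime, and $\cO_{K_i}^\times=\cO_F^\times$. So $\cO_{K_i}$ and $\lambda_i$ form a datum. The theorem follows from Lemma~\ref{l:sylow} with $\fc=\cO_F$ and Proposition~\ref{p:many}.
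\end{proof}

\begin{proof}[Proof of Theorem~$\ref{t:conductor}$]
For $\N\fq$ large, the order $\cO=\cO_F+\fq\cO_K$ and the character $\psi_0(\fb)=\lambda(\fb\cO_K)$ form a datum. Condition (b) holds for any $\ell\ne p$ that splits completely in $K$. The order of $\Pic(\cO)$ divides $\#\Pic(\cO_K)\cdot(\N\fq^2-1)$, so $\#P$ is bounded in terms of $B$. By Lemma~\ref{l:sylow} and Proposition~\ref{p:many}, the number of $\chi$ for which $\Lalg(\psi_0\chi)$ is a unit tends to infinity. All but at most $\#\Pic(\cO_K)$ of these characters have conductor $\fq$.

For $\chi$ of conductor $\fq$ we have $L(s,\psi_0\chi)=L(s,\lambda\chi)$. The Euler factors agree away from $\fq$, and the factor of $L(s,\lambda\chi)$ at $\fq$ is $1$. The factor of $L(s,\psi_0\chi)$ at $\fq$ is a sum over the principal ideals of finite index in the local ring $\cO_\fq$. The maximal ideal $\fq\cO_{K,\fq}$ of this ring is stable under $\cO_{K,\fq}^\times$, on which $\chi$ is nontrivial. So the proper ideals contribute zero, and this factor is also $1$.

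Finally, by Chebotarev's theorem, the density of the primes with $\ord_p(\N\fq^2-1)>B$ tends to zero as $B\to\infty$. This gives the last assertion.
\end{proof}

\end{document}
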